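\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\s}{\mathfrak s}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\ga}{\boldsymbol\gamma}
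\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\spc}{\operatorname{Spin}^c}

\begin{document}

\title{Computing Heegaard Floer cobordism maps over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipshitz, Manolescu and Wang computed the rank of the map that a cobordism induces on hat Heegaard Floer homology, with mod $2$ coefficients and under a hypothesis on first homology. We give an algorithm for the map itself, up to its overall sign, for an arbitrary cobordism between connected three-manifolds, in all four versions of the theory and with integer coefficients. It also computes the naturality maps and the integer-valued mixed invariants of closed four-manifolds. The method is to choose the complex structure on the Heegaard surface so that holomorphic disks become real algebraic curves.
\end{abstract}

\maketitle

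\section{Introduction}

Heegaard Floer theory was introduced by Ozsv\'ath and Szab\'o in \cite{OS1}, \cite{OS2}, \cite{OS3}. To a closed, connected, oriented, based three-manifold $Y$ with a $\spc$ structure $\s$ it assigns a complex $CF^-(Y,\s)$ of finitely generated free $\Z[U]$-modules. The hat, plus and infinity versions are obtained from it by changing coefficients. A connected cobordism $W$ from $Y_0$ to $Y_1$, with a path joining the basepoints and a $\spc$ structure $\ttt$, gives a chain map
\[
F_{W,\ttt}\colon CF^-(Y_0,\ttt|_{Y_0})\to CF^-(Y_1,\ttt|_{Y_1}),
\]
considered up to homotopy and sign. Similar maps identify the complexes of different Heegaard diagrams for one manifold. Their naturality was proved over $\F=\Z/2\Z$ in \cite{JTZ}, up to sign in \cite{Gar}, and over $\Z$ in \cite{AM}.

Information is lost in passing from $\Z$ to $\F$. The mixed invariants of closed four-manifolds, built from the plus and minus maps, are integers, conjecturally equal to the Seiberg--Witten invariants. In dimension three, every finite cyclic group is a summand of the Heegaard Floer homology of some homology sphere \cite{CLW}.

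All these objects are defined by counting pseudoholomorphic curves, so it is not evident that a finite procedure can evaluate them. Over $\F$ much is known. Sarkar and Wang \cite{SW} computed $\widehat{HF}$ from nice diagrams. Lipshitz, Manolescu and Wang \cite{LMW} found the rank of the hat cobordism map when the first homology of each end surjects onto $H_1(W;\Z)/\text{torsion}$, and pointed to naturality as the missing ingredient. For the hat version, bordered Floer homology has since given algorithms for arbitrary cobordism maps \cite{LOT}, \cite{Coh}, and for the mapping class group action and the conjugation involution \cite{HL}. Manolescu, Ozsv\'ath and Thurston \cite{MOT} computed the completed minus, plus and infinity groups and the mixed invariants, again over $\F$. Signs are available for grid complexes \cite{MOST} and for hat complexes of nice diagrams \cite{OSS}. To our knowledge, no general algorithm was known over $\Z$ for the other versions or for the mixed invariants; compare \cite{Man}.

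The purpose of this paper is to compute the whole theory over $\Z$. Theorem~\ref{thm:main} gives an algorithm which attaches an explicit complex $CF^-$ to each Heegaard diagram, and to each cobordism the matrix of $\pm F_{W,\ttt}$ between these fixed complexes. There is no hypothesis on $W$ or $\ttt$, and no completion. As consequences we obtain the integral mixed invariants, the action of diffeomorphisms, and the minus version of involutive Heegaard Floer homology of an arbitrary three-manifold. The last of these appears to be new even over $\F$.

The idea is as follows. Suppose that the Heegaard surface $\Sigma$ carries a meromorphic function which is real on all the attaching circles, as in the theory of Belyi maps \cite{Bel}. It induces a finite map $\Sym^g(\Sigma)\to\CP^g$ taking the Heegaard tori into $\mathbb{RP}^g$. By Schwarz reflection, a holomorphic polygon projects to half of a real rational curve of known degree, so the polygons can be found by quantifier elimination. (Doubling disks to real curves is familiar from open Gromov--Witten theory \cite{Sol}.) For this to be useful we must show that the integrable complex structure on $\Sym^g(\Sigma)$ can be made regular, that such functions exist after a small perturbation, and that the complexes for different complex structures can be compared. We must also compute signs.

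We should say what is not achieved. The algorithm is exact, but it involves exhaustive searches, and we give no bound on its running time. It is not a rule for reading counts off domains, like the one for nice diagrams. We do not fix the overall sign of $F_{W,\ttt}$. Finally, we evaluate the maps from their definition, and add nothing to the theorems asserting their invariance.

In Section~\ref{sec:poly} we show how to find holomorphic polygons, and their signs, when a function as above is given. Section~\ref{sec:exist} proves the transversality and approximation results. In Section~\ref{sec:maps} we treat changes of complex structure and handle additions, and prove the main theorem. Section~\ref{sec:ex} contains an example.

Coefficients are in $\Z$ unless we say otherwise.

\section{Holomorphic polygons in algebraic Heegaard diagrams}\label{sec:poly}

\subsection{Preliminaries}

By a \emph{diagram} we mean a pointed Heegaard diagram $(\Sigma,\al,\be,z)$ or triple diagram $(\Sigma,\al,\be,\ga,z)$, with a $\spc$ structure for which it is strongly admissible \cite[Definitions 4.10 and 8.8]{OS1}. We consider only generators and classes in this $\spc$ structure. The curves meet transversely, without triple points. Their union is a graph $G$, whose vertices we call \emph{crossings}; the components of $\Sigma\setminus G$ are \emph{regions}. We may assume that every curve contains a crossing. After stabilizing, we also assume that the genus $g$ exceeds two, so that a homotopy class is determined by its corners and its domain.

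Let $j$ be a complex structure on $\Sigma$, and give $X=\Sym^g(\Sigma)$ the induced integrable structure. A \emph{polygon} is a continuous map $u$ from the closed upper half-plane, including $\infty$, to $X$, holomorphic in the interior and with the usual boundary conditions on the tori. It is a \emph{strip}, with corners at $0,\infty$, or a \emph{triangle}, with corners at $0,1,\infty$. We write $\zeta$ for the coordinate on the half-plane and $\mu$ for the Maslov index. In a triple diagram we include the strips of all three pairs.

Complex structures carry the $C^k$ topology, with $k$ large and fixed. Changing $j$ amounts to moving in Teichm\"uller space and moving the curves, so nearby symmetric products can be identified together with their tori. We use the following facts from \cite[Sections 3, 4 and 8]{OS1}.

\begin{enumerate}
\item[(F1)] Polygons have nonnegative domains, and only finitely many classes with nonnegative domain have index below a given bound. By the index formulas of \cite{Lip}, \cite{Sar}, these are the integer solutions of explicit linear inequalities, so they can be listed.
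\item[(F2)] A nonconstant class in $\pi_2(\x,\x)$ with nonnegative domain has index at least two. This is a restatement of strong admissibility.
\item[(F3)] Polygons in a fixed class, for a convergent sequence of structures, subconverge to a broken polygon. Sphere and disk bubbles represent positive multiples of $[\Sigma]$, and $\mu([\Sigma])=2$.
\end{enumerate}

\begin{definition}
A nonconstant class with nonnegative domain is {\bf small} if it is a class of strips with $\mu\le1$ or of triangles with $\mu\le0$. The structure $j$ is {\bf regular} if the moduli spaces of all small classes are transversely cut out.
\end{definition}

Order the small classes $\phi_1,\phi_2,\dots$ by the sum of their multiplicities.

\begin{lemma}\label{lem:stable}
Suppose that the moduli spaces of $\phi_1,\dots,\phi_{i-1}$ are transversely cut out for $j$. Then representatives of $\phi_i$, for structures converging to $j$, subconverge modulo translation to an unbroken representative. Hence transversality for $\phi_1,\dots,\phi_i$ is an open condition, and where it holds the signed counts are locally constant. This remains true for almost complex structures near $\Sym^g(j)$.
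\end{lemma}

\begin{proof}
If a limit breaks or bubbles, its component polygons have smaller domains than $\phi_i$. So its nonconstant strips have index at least $1$, its triangle has index at least $0$, and its bubbles have index at least $2$. The total is at least $2$ for a class of strips and at least $1$ for a class of triangles, a contradiction. The rest follows by induction from the implicit function theorem.
\end{proof}

Thus the counts for a regular $j$ equal those for a nearby generic almost complex structure, which are the counts used in \cite{OS1}.

A class of strips is \emph{effective} for $j$ if it is a juxtaposition of classes of holomorphic strips, plus a nonnegative multiple of $[\Sigma]$. By (F3), this is a closed condition on $j$. A path of structures \emph{avoids} a set $\cC$ of classes if no member of $\cC$ is effective at any point of the path. Let $\cC_0$ be the set of small classes of strips with $\mu\le0$. A path of regular structures avoids $\cC_0$.

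Recall that a change of structure induces a continuation map. Up to homotopy, it is independent of the path and commutes with triangle maps \cite[Sections 6 and 8]{OS1}, \cite{JTZ}, \cite{AM}.

\begin{lemma}\label{lem:cont}
Let $A$ be a set of generators. If a path avoids the classes in $\cC_0$ that start in $A$, then the continuation map between small generic perturbations of its ends can be taken to fix each element of $A$. If it avoids those that end in $A$, the map can be taken to commute with projection onto the span of $A$. The same holds for paths of almost complex structures.
\end{lemma}

\begin{proof}
Subdivide the path. If one of the classes in question had a continuation solution on arbitrarily short subintervals, compactness would make it effective at some point. So for a fine subdivision only the constant classes contribute to the relevant columns or rows, and they give the identity.
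\end{proof}

\subsection{Algebraic structures}

\begin{definition}\label{def:alg}
An {\bf algebraic structure} on a diagram is a complex structure $j$ together with a meromorphic function $f$ that is finite and real on $G$. We require that at each crossing $p$ there be a holomorphic coordinate $\xi$ in which $f=f(p)+\xi^2$, the curve from the earlier family is the real axis, and the other curve is the imaginary axis.
\end{definition}

The curves are then real analytic. An algebraic structure on a triple diagram restricts to one on each pair.

Our computational tools are the standard algorithms for semi-algebraic sets: quantifier elimination, cylindrical decomposition, triangulation and the computation of connected components \cite{BPR}. Projective spaces are regarded as real algebraic sets, and projective curves and their symmetric products are described by Chow coordinates.

For $N\ge1$, let $\cP_N$ be the set of the following data:
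\begin{itemize}
\item a smooth curve $C\subset\CP^N$ of degree at most $N$, and a ratio $f$ of two linear forms;
\item labelled points marking the crossings and the regions;
\item on each attaching circle, one point at which $df\neq0$.
\end{itemize}
A circle is determined by its point, as the smooth closed branch of $f^{-1}(\R)$ through it. We require the circles to have the combinatorics of the diagram, to satisfy Definition~\ref{def:alg}, and to miss the zeros of the denominator of $f$. We also require their derivatives with respect to arclength, up to order $k+2$, to be bounded by $N$.

The set $\cP_N$ is semi-algebraic. By Arzel\`a--Ascoli and the uniqueness of the branches, the circles, and hence the complex structure on the diagram, vary continuously over it.

A \emph{model} is a point of some $\cP_N$ with a \emph{marking}: an identification of $C$ and its circles with the diagram, up to isotopy. Every algebraic structure gives a model. We identify two models if some biholomorphism matches their circles and markings.

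\begin{prop}\label{prop:semi}
As the point of $\cP_N$ varies, the holomorphic representatives of a class $\phi$ form a semi-algebraic family of maps, and a description of this family can be computed. In particular, the subset of $\cP_N$ where a class is effective is semi-algebraic and can be computed.
\end{prop}

\begin{proof}
The map $\Pi=\Sym^g(f)\colon X\to\Sym^g(\CP^1)=\CP^g$ is finite and sends the tori into $\mathbb{RP}^g$. If $u$ represents $\phi$, then $\Pi\circ u$ extends by reflection to a real rational map $r\colon\CP^1\to\CP^g$. To find its degree, intersect with the hyperplane of divisors containing a generic nonreal $c$. The two half-planes contribute the multiplicities of $\phi$ over $c$ and over $\bar c$, so
\[
\deg r=\sum_{f(p)\in\{c,\bar c\}}n_p(\phi)\le 2\deg f\cdot\max_p n_p(\phi).
\]
Conversely, any continuous lift $u$ of a rational map $r$ through $\Pi$ is holomorphic. Indeed, its graph lies in the complex curve $\{\Pi(x)=r(\zeta)\}$, whose reduction is unbranched over all but finitely many $\zeta$, and these finitely many singularities are removable.

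Let $b$ denote a point of $\cP_N$ together with a map $r$ satisfying the degree bound. Take a cylindrical decomposition of $\{(b,\zeta,x):\Pi(x)=r(\zeta)\}$, with the variables in this order. Since $\Pi$ is finite, over each cell of $(b,\zeta)$-space the set is a finite disjoint union of continuous graphs. For fixed $b$ the cells in the $\zeta$-plane are connected, so a continuous lift selects one graph over each. There are finitely many possible selections. For each of them, continuity, the boundary and corner conditions, and the multiplicities in the regions are first-order conditions on $b$. Quantifier elimination gives the family. The last assertion follows because a class has finitely many decompositions into classes with nonnegative domains.
\end{proof}

We will repeatedly use the following principle. A \emph{certificate} is a finite collection of models, semi-algebraic paths and semi-algebraic maps, subject to first-order conditions and to conditions on markings. A marking is transported along a semi-algebraic path by triangulating the total space. In a semi-algebraic family of paths, the result is constant on the pieces of a semi-algebraic partition, by Hardt's triviality theorem. So, by the Tarski--Seidenberg theorem, if a certificate exists then one exists with real algebraic coefficients. Such candidates can be enumerated and checked. \emph{To find a certificate, it therefore suffices to prove that one exists.}

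\subsection{Frames and signs}\label{sec:signs}

The linearized problem at a polygon $u$ is the holomorphic bundle $u^*TX$, with boundary conditions given by the tangent spaces of the tori. Define the \emph{standard problem} to be the trivial bundle $\C^g$ with boundary condition $\lambda_1\R\oplus\dots\oplus\lambda_g\R$, where
\[
\lambda_1=\frac{\sqrt\zeta}{\zeta+i},\quad\lambda_2=\dots=\lambda_g=\sqrt\zeta\quad\text{for strips},\qquad
\lambda_1=\dots=\lambda_g=\sqrt{\frac{\zeta(\zeta-1)}{\zeta+i}}\quad\text{for triangles}.
\]
A \emph{frame} along $u$ is a holomorphic isomorphism from the standard problem to the linearized problem which extends continuously to an isomorphism at the corners. For a strip, we ask that it send $(\lambda_1,0,\dots,0)$ to $\zeta\partial_\zeta u$.

\begin{lemma}\label{lem:frame}
In a model, a strip of index one or a triangle of index zero is transversely cut out if and only if it has a frame. Every frame is semi-algebraic.
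\end{lemma}

\begin{proof}
Near a corner, say $\zeta=0$, there are coordinates on $X$ in which the boundary condition is $\sqrt\zeta\,\R^g$. The decaying holomorphic solutions are $\sqrt\zeta$ times real power series in $\zeta$. Doubling therefore produces a vector bundle on $\CP^1$, defined over $\R$, whose real $H^0$ and $H^1$ are the kernel and cokernel of the linearized operator. By the Birkhoff--Grothendieck theorem, it splits over $\R$ as $\bigoplus\cO(a_l)$.

The cokernel vanishes exactly when all $a_l\ge-1$, and the index is $\sum(a_l+1)$. So transversality means that the bundle is $\cO\oplus\cO(-1)^{g-1}$ for a strip, or $\cO(-1)^g$ for a triangle. These are the doubles of the standard problems. The first claim follows, after scaling the summand $\cO$.

Now let $e$ be the image under a frame of the section $(0,\dots,\lambda_m,\dots,0)$. Away from the diagonal, $u$ has $g$ sheets $v_l$ mapping to $\Sigma$, and $e$ has components $e_l\in T_{v_l}\Sigma$. Put $y_l=df(e_l)$ if $v_l$ is nonconstant. If $v_l$ is constant, its value is a crossing, and we put $y_l=d\xi(e_l)^2$. The $y_l$ are real along the boundary. They grow at most polynomially near the corners and near the finitely many points where $u$ meets the diagonal or a pole of $f$. By reflection, their elementary symmetric functions are rational in $\zeta$. On a dense open set these functions and $u$ determine $e$ up to finitely many choices. Since $u$ is semi-algebraic and $e$ is continuous, $e$ is semi-algebraic.
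\end{proof}

Order and orient the curves. Their tangent vectors trivialize the tangent bundles of the tori, and so give Lie group Spin structures. We use these to orient the moduli spaces, as in \cite{AM}; see also \cite[Section 11]{Sei}. Only the following features of the construction are needed.

A generator $\x$ has an orientation line $o(\x)$. It depends functorially on the datum $V_\x$ consisting of $T_\x X$ and the tangent spaces of the two tori, with their Spin structures. The deck transformation of either Spin structure acts on $o(\x)$ by $-1$. A rigid polygon gives an isomorphism from the lines at its inputs to the line at its output. This depends functorially on the linearized problem with its Spin structures and, for a strip, on the kernel element $\zeta\partial_\zeta u$. All of this is continuous in families and compatible with direct sums.

\begin{prop}\label{prop:sign}
The sign of a polygon can be computed from a frame.
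\end{prop}

\begin{proof}
Each $V_\x$ is isomorphic to one of two standard data $V^\pm=(\C^g,\R^g,i\R^g)$, which differ in the orientation of $i\R^g$. The isomorphisms $V^\pm\to V_\x$, including their lifts to the Spin structures, form a fourfold cover of $GL_g^+(\R)$ with two components. By Gram--Schmidt and the Clifford algebra description of $\operatorname{Spin}(g)$, this cover is semi-algebraic. Its components carry a fixed generator of $o(V^\pm)$ to the two generators of $o(\x)$. Choosing a component for each $\x$ gives a basis of the complex.

For each way of orienting its boundary conditions, equip the standard problem once and for all with Spin structures and with identifications of its corners with $V^\pm$. Let $c=\pm1$ be its sign. The problem is a direct sum of problems of rank one, and we may take all summands after the first to be identical. So $c$ is determined, for every $g$, by finitely many universal signs and the Koszul rule. These signs express the choice of conventions and do not depend on the diagram.

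A frame pulls back the orientations of the tori, and so selects one of these standard problems. Along each side of the polygon it is a semi-algebraic path of matrices relative to the tangent vectors of the curves. Lift these paths to the Spin structures. At each corner $\x$ we obtain an isomorphism $V^\pm\to V_\x$. Put $\epsilon_\x=1$ if it lies in the chosen component, and $\epsilon_\x=-1$ otherwise. By functoriality the sign of the polygon is $c\prod\epsilon_\x$. Lifting a semi-algebraic path to a finite semi-algebraic cover, and locating its endpoints, are computations of connected components.
\end{proof}

The same calculation handles any identification of orientation lines induced by a linear isomorphism or a direct sum. Such identifications enter the maps for diffeomorphisms and connected sums below.

\section{Regular algebraic structures for arbitrary diagrams}\label{sec:exist}

Let $P\subset G$ be a finite set consisting of the crossings and at least two further points on each edge. At each point of $P$ fix an oriented smooth chart $\xi$ in which the curves are coordinate axes, ordered at a crossing as in Definition~\ref{def:alg}. Let $\cJ$ be the space of complex structures for which these charts are holomorphic on some neighborhood of $P$. In terms of Beltrami coefficients, $\cJ$ is convex. Paths in $\cJ$ are understood to be constant near $P$. Any algebraic structure can be moved into $\cJ$ by an isotopy preserving $G$.

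\subsection{Transversality}

We will achieve transversality by moving the curves. This technique is due to Oh \cite{Oh}. In Heegaard Floer theory it is usually applied to domains satisfying a boundary injectivity condition \cite[Proposition 3.9]{OS1}, \cite[Section 3]{Lip}. We need it for all small classes.

Let $u$ be a polygon for $j\in\cJ$. Let $S$ be the normalization of $\{(\zeta,p):p\in u(\zeta)\}$, and $v\colon S\to\Sigma$ the projection. Over each side of the polygon, $\partial S$ has $g$ arcs, one mapping to each curve of the corresponding family.

An element $\eta$ of the cokernel is a holomorphic one-form with values in $u^*T^*X$ which decays at the corners and, along the boundary, is real on vectors tangent to the tori. Pulling back covectors by $\Sigma^g\to X$, we regard it as a holomorphic section on $S$, locally a multiple of $d\zeta\otimes d\xi$. Moving a curve along a vector field $Y$ changes the equation by a term whose pairing with $\eta$ is, up to sign, the integral of $\operatorname{Im}\eta(Y)$ over the arc mapping to that curve.

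\begin{lemma}\label{lem:local}
Suppose that an arc of $\partial S$ maps to a curve $c$ and has distinct endpoints $p,p'\in c$. If $\eta$ pairs to zero with all variations of $c$ supported in a small punctured neighborhood of $p$, then $\eta$ vanishes on the component of $S$ containing the arc.
\end{lemma}

\begin{proof}
Rotate the chart at $p$ so that $c$ is the real axis. Let $\gamma$ be the restriction of $v$ to the arc. Where $\gamma$ lies in the chart, write $\eta=a(s)\,ds\otimes d\xi$, with $s$ a parameter on the arc and $a$ real. The hypothesis says that the pushforward of the measure $a\,|ds|$ under $\gamma$ vanishes on a punctured interval about $0$. So for small $r$,
\[
M_\pm(r)=\int_{0<\pm\gamma<r}a\,|ds|=0.
\]
By reflection, $\gamma$ and $a$ are analytic near $\gamma^{-1}(0)$. Also $\gamma$ is nonconstant, and its other end stays away from $p$. Thus $M_\pm$ is a sum of contributions from the end at $p$ and from finitely many interior points of the arc.

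At an interior point choose an analytic parameter $t$ with $\gamma=\pm t^m$. Write the measure as $A'(t)|dt|$, with $A$ analytic and $A(0)=0$. If $m$ is even, the point contributes $A(r^{1/m})-A(-r^{1/m})$ to one of $M_\pm$. Every exponent in this series has even denominator in lowest terms. If $m$ is odd, we may take $\gamma=t^m$. The point then contributes $A(r^{1/m})$ to $M_+$ and $-A(-r^{1/m})$ to $M_-$.

At the end, use the square root of a local coordinate at the corner. This parametrizes a neighborhood of the corner in $S$ by a quadrant, whose sides $v$ maps to the two axes. Reflecting in both sides shows that $v$ extends to an odd holomorphic function. It also shows that the coefficient of $d\xi$ in $\eta$, which decays, extends to a holomorphic one-form. After reparametrizing, and reversing the axis if necessary, we have $\gamma=t^n$ for $t>0$, with $n$ odd. The end contributes $A_0(r^{1/n})$ to $M_+$, with $A_0$ analytic, and nothing to $M_-$.

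Now keep only the exponents with odd denominator. Let $\sum b_qr^q$ be the sum of the series $A(r^{1/m})$ over the interior points with $m$ odd. The equation $M_-=0$ gives $\sum\pm b_qr^q=0$, where the sign depends only on the parity of the numerator of $q$. So all $b_q$ vanish. Then $M_+=0$ gives $A_0=0$. Hence $\eta$ vanishes on an interval of the boundary, and so on the component.
\end{proof}

\begin{prop}\label{prop:trans}
Regular structures are dense in $\cJ$. More precisely, in a double diagram, for every $j\in\cJ$ there is a diffeomorphism $\psi$ such that $\psi^*j$ is regular, with $\psi$ arbitrarily close to the identity, supported arbitrarily near the crossings, and supported away from $\al\cup P$.
\end{prop}

\begin{proof}
Assume inductively that $\phi_1,\dots,\phi_{i-1}$ are transversely cut out, and let $u$ represent $\phi_i$. Choose one of the families of curves on the boundary of $u$, taking $\be$ in a double diagram. Suppose that $\eta$ pairs to zero with all variations of this family supported near the crossings but away from them. We claim that $\eta=0$.

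If $u$ is a triangle, every boundary arc has distinct endpoints, because there are no triple points. Lemma~\ref{lem:local} then applies to every component of $S$.

Suppose that $u$ is a strip. On a component where $v$ is constant, $\eta$ extends by reflection to a holomorphic one-form on the $\sqrt\zeta$-sphere, so it vanishes. Suppose that $v$ is nonconstant on some component to which the lemma does not apply. Then the incoming and outgoing corners of that component coincide, so its domain $D$ defines a nonconstant class in $\pi_2(\x,\x)$. By (F2), $\mu(D)\ge2$. Replacing the component by constant strips at its corners gives a holomorphic strip in the class $\phi_i-D$. This class has negative index and precedes $\phi_i$, contradicting the inductive hypothesis. The claim follows.

By Lemma~\ref{lem:stable}, the moduli space of $\phi_i$ is compact modulo translation. So finitely many of the variations span the cokernel at all of its points. Their flows give a finite-dimensional family of diffeomorphisms. By the same lemma, the parametrized moduli space is transversely cut out over a small ball in this family. Sard's theorem gives a small $\psi$ for which $\phi_i$ is transversely cut out, and the earlier classes remain so. Since $\psi^*j\in\cJ$, the induction continues.
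\end{proof}

\subsection{Approximation by algebraic structures}

\begin{prop}\label{prop:approx}
Algebraic structures are dense in $\cJ$. If two algebraic structures $(j_0,f_0)$, $(j_1,f_1)$ are joined by a smooth path in an open set $\cU\subset\cJ$, then they are joined in $\cU$ by a path of algebraic structures which comes from a continuous path in some $\cP_N$.
\end{prop}

We prove the statement about paths in three steps. Density follows from the same construction, applied to a single structure and with no conditions at the ends.

\subsection*{Step 1. Choosing functions on $G$}

Call a smooth function $h\colon G\to\R$ \emph{adapted} to $j$ if, near $P$ and near each of its critical points, it is the restriction of a nonconstant holomorphic function. At a crossing this function must have the form $h(p)+a\xi^2+\cdots$ with $a>0$. For a family, we require the extensions to be smooth on an open subset of $\Sigma\times[0,1]$.

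There is a function $h$ adapted to every $j\in\cJ$. Take it to be $\xi^2$ near the crossings, and polynomial in the charts near the other points of $P$. On each edge give it one or two nondegenerate critical points, as the signs at the two ends require, and place them at points of $P$.

We next join $f_0|_G$ to $h$ through functions adapted to $j_0$. Close to each end of each edge, choose a short interval on which $f_0$ and $h$ are strictly monotone in the same sense. The edges are real analytic for $j_0$. So there is a function $h^*$, $C^2$-close to $h$, which equals $h$ between each interval and its crossing and is real analytic between the two intervals of each edge. The functions on the segment from $f_0$ to $h^*$ have no critical points in the intervals and are analytic elsewhere. Those on the segment from $h^*$ to $h$ have their critical points near $P$, where they are analytic. Hence both segments consist of adapted functions.

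Do the same for $j_1$. After reparametrizing, we have a smooth path $(j_\tau,h_\tau)$ with $j_\tau\in\cU$ and $h_\tau$ adapted to $j_\tau$. It equals $(j_0,f_0|_G)$ and $(j_1,f_1|_G)$ near the ends.

\subsection*{Step 2. Making the functions holomorphic near $G$}

Along an edge choose a transverse coordinate $y$. The Cauchy--Riemann equation determines the formal expansion in $y$ of an extension of $h_\tau$. Truncate it at order $k+2$, and patch it with the given holomorphic extensions, using $f_0$ and $f_1$ near the ends of the path. This gives smooth extensions, still denoted $h_\tau$, for which $\bar\partial h_\tau$ vanishes near $P$ and near the critical points, and is $O(y^{k+2})$ along $G$.

The Beltrami coefficient $\nu_\tau=\bar\partial h_\tau/\partial h_\tau$ is therefore smooth near $G$ and is $O(y^{k+2})$. If $\chi$ is a cutoff function equal to $1$ near $0$, then $\chi(y/\delta)\nu_\tau\to0$ in $C^k$ as $\delta\to0$. Deform $j_\tau$ by this coefficient, with $\delta$ small. The path remains in $\cU$ and its ends are unchanged. Now $h_\tau$ is holomorphic on a fixed neighborhood of $G$.

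\subsection*{Step 3. Extending the functions to $\Sigma$}

Choose a finite set $D\subset\Sigma\setminus G$ which meets every region and contains the poles of $f_0$ and $f_1$. Let $L_\tau(n)$ be the space of $j_\tau$-meromorphic functions with poles bounded by $nD$. For large $n$ these spaces form a vector bundle over $[0,1]$.

Fix a sufficiently thin neighborhood $K_0$ of $G$. We claim that for every $\epsilon>0$ there are $n$ and a continuous section $f_\tau\in L_\tau(n)$, with the given values at the ends, such that
\begin{equation}\label{eq:runge}
f_\tau-h_\tau=q_\tau\,(dh_\tau)^2\quad\text{on }K_0,\qquad q_\tau\text{ holomorphic},\quad|q_\tau|<\epsilon.
\end{equation}
Here $q_\tau$ is a section of the square of the tangent bundle.

First fix $\tau$. Take a slightly larger compact regular neighborhood $K$ of $G$, with no zeros of $dh_\tau$ on $\partial K$. Every component of $\Sigma\setminus K$ meets $D$. By Runge's theorem for compact Riemann surfaces \cite{Roy}, $h_\tau$ is a uniform limit on $K$ of meromorphic functions with poles in $D$. By Riemann--Roch, for large $n$ the restriction of $L_\tau(n)$ to the divisor of $(dh_\tau)^2$ in $K$ is surjective. So we can correct the approximations to agree with $h_\tau$ on this divisor, and the maximum principle gives \eqref{eq:runge}. The restriction map remains surjective for nearby $\tau$, so the solution extends continuously to an interval. Condition \eqref{eq:runge} is convex in $f_\tau$, and a partition of unity proves the claim.

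We finish with a device of Tougeron \cite{Tou}. Drop $\tau$ from the notation. In a local coordinate, Taylor's formula turns the equation
\[
h\bigl(\xi+h'(\xi)w\bigr)=f(\xi)\qquad\text{into}\qquad w+w^2\rho(\xi,w)=q(\xi),
\]
with $\rho$ holomorphic. For small $\epsilon$ there is a small holomorphic solution $w(\xi)$. Thus locally $f=h\circ\psi$, with $\psi$ holomorphic and close to the identity. Such a $\psi$ is unique, because $h$ is locally injective away from its critical points. Hence the local solutions glue on a neighborhood of $G$.

Using a cutoff, extend $\psi$ to a diffeomorphism of $\Sigma$ close to the identity. Then $\psi_*j$ lies in $\cU$ and equals $j$ near $G$. The function $f\circ\psi^{-1}$ is meromorphic for $\psi_*j$ and equals $h$ near $G$. This is an algebraic structure. It depends continuously on $\tau$, and $\psi$ is the identity at the ends. Embedding the curves by $L_\tau(n)$ gives a path in some $\cP_N$. This proves Proposition~\ref{prop:approx}.\qed

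\subsection{Counting polygons}

\begin{corollary}\label{cor:paths}
Regular models are dense in $\cJ$. If two models are joined by a smooth path in $\cJ$ avoiding a finite set $\cC$ of classes, then they are joined by a semi-algebraic path in some $\cP_N$ which avoids $\cC$ and respects the markings.
\end{corollary}

\begin{proof}
The first statement combines Lemma~\ref{lem:stable} with Propositions~\ref{prop:trans} and~\ref{prop:approx}. For the second, avoiding $\cC$ is an open condition, so Proposition~\ref{prop:approx} gives a continuous path in the subset of $\cP_N$ where no class of $\cC$ is effective. This subset is semi-algebraic by Proposition~\ref{prop:semi}. Triangulating it, we see that the path is homotopic within it, relative to its ends, to a semi-algebraic one.
\end{proof}

\begin{theorem}\label{thm:count}
There is an algorithm which, given a double or triple diagram, finds a regular model. For any regular model with algebraic coefficients, it computes the signed count of every class of strips of index one and of triangles of index zero.
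\end{theorem}

\begin{proof}
A certificate of regularity lists the representatives of each small class, modulo translation, with a frame for each. For strips with $\mu\le0$ and triangles with $\mu<0$, the list must be empty. That a list is complete and without repetition is a first-order condition, by Proposition~\ref{prop:semi}. By Lemmas~\ref{lem:stable} and~\ref{lem:frame}, a model has a certificate exactly when it is regular. Regular models exist by Corollary~\ref{cor:paths}, so the search terminates. Proposition~\ref{prop:sign} supplies the signs.
\end{proof}

\section{Computing maps induced by cobordisms}\label{sec:maps}

The map $F_{W,\ttt}$ is defined in \cite{OS3} as a composition of elementary maps. Accordingly, a \emph{presentation} of $(W,\ttt)$ is a finite sequence of double diagrams in which each term is obtained from the preceding one by one of the following steps:
\begin{enumerate}
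\item[(i)] a diffeomorphism;
\item[(ii)] a stabilization, a destabilization, or the addition of a one- or three-handle;
\item[(iii)] an isotopy or handleslide, or the addition of two-handles, specified by a triple diagram.
\end{enumerate}
Every $(W,\ttt)$ has a presentation; the steps other than handle additions give the naturality maps. Each step is defined for its own choice of complex structure. We therefore begin by comparing different choices.

\subsection{Changes of complex structure}

\begin{prop}\label{prop:change}
Given two regular models of a double diagram $\cH$, one can compute a chain map homotopic to the continuation map between their complexes.
\end{prop}

\begin{proof}
Write $\cH=(\Sigma,\al,\be,z)$. Let $\be'$ be a small isotopic translate of $\be$, with $\beta_i'$ meeting $\beta_i$ in two points. Put $\cT=(\Sigma,\al,\be,\be',z)$ and $\cH'=(\Sigma,\al,\be',z)$. These are strongly admissible, since the additional periodic domains are thin and have multiplicities of both signs.

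For a regular model $m$ of $\cT$, Theorem~\ref{thm:count} computes the triangle map $F_m\colon CF^-(\cH)\to CF^-(\cH')$ whose second input is the top generator of $(\be,\be')$. It is a homotopy equivalence \cite[Section 9]{OS1}, \cite[Proposition 11.4]{Lip}. A homotopy inverse and the two homotopies form a finite list of matrices over $\Z[U]$, so they can be found by enumeration. Continuation maps fix the top generator of $(\be,\be')$, by its grading and (F2), and so they commute with the maps $F_m$ up to homotopy.

We use two kinds of \emph{link} between regular models of $\cH$.
\begin{enumerate}
\item[(I)] The models are joined by a semi-algebraic path avoiding $\cC_0$. By Lemma~\ref{lem:cont}, the continuation map is the identity matrix.
\item[(II)] The models are restrictions of regular models $m,m'$ of $\cT$, whose restrictions to $\cH'$ are joined by a link of type (I) for $\cH'$. The continuation map is then homotopic to $F_{m'}^{-1}\circ F_m$.
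\end{enumerate}
A chain of links is a certificate from which the continuation map can be computed. It remains to prove that one exists.

Let $\cJ(\cT)$ be the space $\cJ$ for $\cT$. Call a point of it \emph{good} if it restricts to a regular model of $\cH$. Good points are dense, by Corollary~\ref{cor:paths}. After isotopies preserving $\al\cup\be$, the two given models are good points. Since $\cJ(\cT)$ is connected, it suffices to show that all good points sufficiently close to any given $j\in\cJ(\cT)$ are joined by chains of links.

Apply Proposition~\ref{prop:trans} to $\cH'$. It gives a diffeomorphism $\psi$, supported away from $\al\cup\be\cup P$, such that $\psi^*j$ is regular for $\cH'$. Let $\cU$ be a convex neighborhood of $\psi^*j$ consisting of structures regular for $\cH'$. If $j',j''$ are good and close to $j$, then $\psi^*j'$ and $\psi^*j''$ lie in $\cU$. As models of $\cH$ they are the same as $j'$ and $j''$, because $\psi$ does not move $\al\cup\be$.

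Approximate them by regular models $m',m''\in\cU$ of $\cT$. If the approximation is close, the segment from $\psi^*j'$ to $m'$ consists of structures regular for $\cH$, so Corollary~\ref{cor:paths} gives a link of type (I). The same holds for $\psi^*j''$ and $m''$. The segment from $m'$ to $m''$ lies in $\cU$, and Corollary~\ref{cor:paths}, applied to $\cH'$, gives a link of type (II).
\end{proof}

\subsection{Maps associated to stabilizations and to one- and three-handles}\label{sec:neck}

These steps relate $\cH$ to a connected sum $\cH\#E$, where $E$ has genus one. For a stabilization, $E$ is the diagram of $S^3$ with one generator $\theta$, and the map is $\x\mapsto\x\times\theta$. For a handle, $E$ is the admissible diagram of $S^1\times S^2$ with two generators $\theta^+,\theta^-$. The one-handle map is $\x\mapsto\x\times\theta^+$. The three-handle map sends $\x\times\theta^-$ to $\x$ and $\x\times\theta^+$ to zero. These formulas hold when the neck is sufficiently long \cite[Section 10]{OS1}, \cite[Section 4.3]{OS3}. Our task is to recognize when it is.

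Define a set $\cC$ of classes in $\cH\#E$ as follows. For a stabilization or destabilization, let $\cC=\cC_0$. For a one-handle, take the classes in $\cC_0$ that start at some $\x\times\theta^+$. For a three-handle, take those that end at some $\y\times\theta^-$.

\begin{lemma}\label{lem:neck}
Let $j$ be regular for $\cH$, and let the complex structure on $E$ range over a compact family. No class in $\cC$ is effective if the neck is sufficiently long and the structure on the $\cH$ side is sufficiently close to that induced by $j$.
\end{lemma}

\begin{proof}
A class from $\x\times\theta$ to $\y\times\theta'$ has the form $\phi\#\phi_0$, and its index is $\mu(\phi)+\gr(\theta)-\gr(\theta')$. For a class in $\cC$ we have $\gr(\theta)\ge\gr(\theta')$, so $\mu(\phi)\le0$. If the lemma failed for this class, compactness under stretching the neck \cite[Section 10]{OS1}, \cite[Section 12]{Lip} would show that $\phi$ is effective for $j$. By regularity, $\phi$ is then constant. Hence $\theta=\theta'$, and $\phi_0$ is a nonnegative periodic domain with multiplicity zero at the neck. By admissibility of $E$ it is zero. But classes in $\cC$ are nonconstant.
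\end{proof}

\begin{prop}\label{prop:neck}
Given a regular model of $\cH$, one can find a regular model of $\cH\#E$ for which the formula above represents the map of the step.
\end{prop}

\begin{proof}
Enlarge $\cP_N$ to allow one separating node away from the circles. The certificate consists of two semi-algebraic paths. The first starts at the nodal union of the given model with a model of $E$, and is afterwards smooth and avoids $\cC$. It induces a marking by $\cH\#E$, up to twists of the neck, which we choose arbitrarily. The second path avoids $\cC$ and joins the end of the first to a regular model.

Suppose that we have such paths. Points of the first path near its start can be joined to the stretched structures used in the definition of the map, within the range of Lemma~\ref{lem:neck}. So there is a path avoiding $\cC$ from those structures to the final model. By Lemma~\ref{lem:cont}, its continuation map leaves the formula unchanged.

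To see that the paths exist, let $f$ be the function of the given model, and choose an algebraic structure on $E$, with function $f_E$. The proof of Proposition~\ref{prop:approx} applies in genus one. A function as in Definition~\ref{def:alg} takes every nonreal value in every region, because its degree there is constant over the connected set $\CP^1\setminus f(G)$. Choose a nonreal regular value $c$ of both $f$ and $f_E$, and a preimage in each of the two regions to be joined. Slit both surfaces there, along the lifts of $[c-\epsilon,c+\epsilon]$, and glue them crosswise.

The two functions combine to give an algebraic structure on $\cH\#E$. Near the neck the surface has equation $w^2=(f-c)^2-\epsilon^2$, so it tends to the nodal union as $\epsilon\to0$. A high power of $f^*\cO(1)$ embeds the family in projective space. For small $\epsilon>0$ it avoids $\cC$, by Lemma~\ref{lem:neck}. The smooth points of $\cP_N$ where no class of $\cC$ is effective, together with the nodal point, form a semi-algebraic set. So we may replace the family by an injective semi-algebraic path. The second path exists by Corollary~\ref{cor:paths}, since avoiding $\cC$ is an open condition.
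\end{proof}

\subsection{Maps associated to two-handle additions}\label{sec:two}

In a step of type (iii), one of the two input pairs of the triple diagram represents a connected sum of copies of $S^1\times S^2$. The map counts triangles with a cycle $\Theta$ as that input, where $\Theta$ generates the top nonzero homology group, a copy of $\Z$.

Theorem~\ref{thm:count} gives a regular model of the triple, its three complexes and its triangle map. The graded pieces of the complex containing $\Theta$ are finitely generated abelian groups, so linear algebra over $\Z$ finds $\Theta$, up to sign and boundaries. This computes the map of the step up to sign and homotopy.

\subsection{Putting it all together}

\begin{theorem}\label{thm:main}
There is an algorithm with the following properties.
\begin{enumerate}
\item[(a)] To each strongly $\s$-admissible pointed Heegaard diagram $\cH$ it assigns an explicit finitely generated free complex $C(\cH)$ over $\Z[U]$, equal to $CF^-(\cH,\s)$ for some generic almost complex structure.
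\item[(b)] To each presentation of a cobordism $(W,\ttt)$, beginning with $\cH_0$ and ending with $\cH_1$, it assigns the matrix of a chain map $C(\cH_0)\to C(\cH_1)$ homotopic to $\pm F_{W,\ttt}$.
\end{enumerate}
The complexes in (b) are those of (a), and do not depend on $W$.
\end{theorem}

\begin{proof}
Let $C(\cH)$ be the complex of the first regular model found by Theorem~\ref{thm:count}. It is the Heegaard Floer complex of a generic structure by Lemma~\ref{lem:stable}.

For each step of a presentation, we can compute the map between \emph{some} regular models of its source and target. For a diffeomorphism, we push a model forward. For the other steps we use Sections~\ref{sec:neck} and~\ref{sec:two}. Proposition~\ref{prop:change} computes the continuation maps relating these models to the chosen ones. The composition of all these maps is, by definition, $F_{W,\ttt}$.
\end{proof}

Changing coefficients gives the other three versions. In particular, setting $U=0$ and reducing mod $2$ recovers the ranks computed in \cite{LMW}, for every $W$.

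\begin{corollary}
The following can be computed algorithmically:
\begin{enumerate}
\item[(a)] the action on $CF^-(Y,\s)$, up to sign and homotopy, of a based diffeomorphism preserving $\s$;
\item[(b)] the mixed invariant $\Phi_{M,\ttt}\colon\Z[U]\otimes\Lambda^*(H_1(M;\Z)/\mathrm{torsion})\to\Z$, up to sign, of a closed oriented four-manifold with $b_2^+(M)>1$, from a presentation of $M$ minus two balls that passes through an admissible cut;
\item[(c)] over $\F$, the involutive complex $CFI^-(Y,\s)$ of \cite{HM} for self-conjugate $\s$, and hence the correction terms $\underline d$ and $\bar d$ of rational homology spheres.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is the case of a presentation without handles and with $\cH_0=\cH_1$.

For (b), let the cut divide the cobordism into $W_1$ and $W_2$. The action of $H_1$ is given by weighted counts of strips \cite[Section 4.2.5]{OS1}, so it is computed by Theorem~\ref{thm:count}. Apply the map for $W_1$, with these actions inserted, to the top generator of $HF^-(S^3)$. Since $b_2^+(W_1)>0$, the resulting cycle is a boundary in $CF^\infty$ \cite{OS3}. Find a primitive by enumeration, project it to $CF^+$, and apply the map for $W_2$. By definition, the invariant is the coefficient of the bottom generator of $HF^+(S^3)$ in the result.

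For (c), a regular model $(j,f)$ of $\cH$ gives the regular model $(-j,-\bar f)$ of the conjugate diagram $(-\Sigma,\be,\al,z)$, with the same polygons. The involution $\iota$ is this identification followed by the naturality map back to $\cH$. A sequence of Heegaard moves in $Y$ realizing the latter can be found by enumerating piecewise linear moves. So Theorem~\ref{thm:main} computes $\iota$, and $CFI^-$ is the cone of $1+\iota$.
\end{proof}

\begin{remark}
We count polygons one class at a time. So we also obtain the complexes with twisted coefficients, and the integral knot Floer complexes of null-homologous knots in any three-manifold. Any other coherent orientation system differs from ours by a multiplicative sign function on classes. This is finite data, and can be inserted in the counts. In particular we can use the system preferred in \cite[Theorem 10.12]{OS2}, which is recognized from the twisted version of $HF^\infty$.
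\end{remark}

\section{An example}\label{sec:ex}

Suppose that all regions of $(\Sigma,\al,\be,z)$ are disks. Then there is an explicit algebraic structure. Map each alpha edge to the path $0\to1\to0$ in $\R$, and each beta edge to $0\to-1\to0$. Extend over each $2n$-gon as an $n$-fold cover of $\CP^1\setminus[-1,1]$ branched at $\infty$. The result is a branched cover $f\colon\Sigma\to\CP^1$ of degree $2|\al\cap\be|$, with local degree two at each crossing. Pulling back the complex structure gives an algebraic structure with
\[
\al=f^{-1}[0,1],\qquad\be=f^{-1}[-1,0].
\]

Each $2n$-gon is a unit disk with coordinate $w$, in which $f=\frac12(w^n+w^{-n})$. Suppose that one of them is embedded and is the domain of a class from $\x$ to $\y$. The class is represented by the strip whose nonconstant sheets are the solutions of $w^n=i(\zeta-i)/(\zeta+i)$. Its projection to $\CP^g$, viewed as the space of polynomials in $Y$ of degree at most $g$, is the real rational curve
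\[
r(\zeta)=\Bigl(Y-\frac{2\zeta}{1+\zeta^2}\Bigr)^nY^{g-n}.
\]
For $n>1$ this curve lies in the discriminant, which is why Proposition~\ref{prop:semi} treats lifts by cell decomposition. A structure with this much symmetry need not be regular. In that case Section~\ref{sec:exist} provides a regular model arbitrarily close to it.

\end{document}
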